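\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=2.5cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gip}{\gamma^{\mathrm{IP}}}
\newcommand{\grw}{\gamma^{\mathrm{RW}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The Spectral Gap for the Interchange Process on Large Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

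\begin{abstract}
In the interchange process (IP) on a weighted hypergraph, each hyperedge is shuffled uniformly at its own rate. Caputo conjectured that the spectral gap of the IP equals that of the random walk (RW) performed by one particle. We prove this for all hypergraphs with a sufficiently large number $N$ of vertices whose hyperedges have size at most $N^{1/500}$. The rates are arbitrary, and different sizes may be mixed. We also separate the gap from the rest of the spectrum. If the sizes are at most $b=N^{o(1)}$, then every eigenvalue that does not come from the RW exceeds the gap by a factor of at least $1+(1-o(1))/(b-1)$. This factor is asymptotically optimal for even $b$.

\medskip\noindent
{\small\bf MSC numbers:} 60K35; 60J27; 20C30; 82C22
\end{abstract}

\section{Introduction}

Our subject is a conjecture of Caputo that compares two Markov processes. Place one labelled particle on each of $N$ vertices, and give each set $B$ of vertices a rate $c_B\ge0$. The sets of positive rate are the hyperedges, which we call \emph{blocks}. At rate $c_B$, the particles in $B$ are rearranged by a uniformly random permutation. This is the interchange process (IP) on the weighted hypergraph. A single particle performs a random walk (RW). Since the RW is a projection of the IP, their spectral gaps satisfy $\gip\le\grw$.

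For graphs, where all blocks have two elements, Aldous conjectured that the gaps are equal. Handjani and Jungreis \cite{HJ} proved this for trees. Starr and Conomos \cite{SC}, and independently Morris \cite{Morris}, proved that $\gip/\grw\to1$ on the hypercubes $\{1,\dots,n\}^d$ as $n\to\infty$. Caputo, Liggett and Richthammer \cite{CLR} then proved equality for all weighted graphs.

Caputo conjectured that equality holds for all weighted hypergraphs; see \cite{Piras,Cesi,AKP}, and \cite{LP} for a recent account. Bristiel and Caputo \cite{BC} treated rates that depend only on $|B|$. Alon, Kozma and Puder \cite{AKP} treated blocks that exceed a fixed common subset by at most two points, certain tree-like hypergraphs, and blocks of size at least $N-1$. None of these results covers arbitrary rates on blocks of size three.

There are also bounds on individual irreducible representations of $S_N$. For graphs, Alon \cite{Alon} showed that a diagram with $k\le N/2$ boxes below its first row has all its eigenvalues at least a universal constant times $k\grw$. For two-row diagrams with fixed $k$ on large hypercubes, see Nachtergaele, Spitzer and Starr \cite{NSS}.

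Our main result is the following.

\begin{theorem}\label{thm:main}
There is an $N_0$ such that
$$\gip=\grw$$
for every weighted hypergraph with $N\ge N_0$ vertices whose blocks have at most $N^{1/500}$ elements.
\end{theorem}

The trivial and standard representations of $S_N$ account for the spectrum of the RW. So Theorem \ref{thm:main} is the case $\epsilon=1$ of the next statement. We write all eigenvalues as nonnegative numbers.

\begin{theorem}\label{thm:second}
For each $\epsilon\in(0,1]$ there is an $N_0(\epsilon)$ with the following property. Let $N\ge N_0(\epsilon)$ and $2\le b\le N^{\epsilon/500}$, and suppose that all blocks have at most $b$ elements. Then every eigenvalue of the IP, in every irreducible representation other than the trivial and standard ones, is at least
$$\Big(1+\frac{1-\epsilon}{b-1}\Big)\grw .$$
\end{theorem}

For even $b$ one cannot take $\epsilon=0$; see Proposition \ref{prop:sharp}. On $\{1,\dots,n\}^d$ with $n$ large, Theorem \ref{thm:main} gives $\gip/\grw=1$ exactly, for any shuffle by blocks of at most $n^{d/500}$ sites, with any shapes and rates. For nearest-neighbor exchanges, Theorem \ref{thm:second} adds that the IP has no eigenvalues below $(2-o(1))\grw$ other than those of the RW.

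\begin{remark}
We do not prove Caputo's conjecture in full. Small $N$ and blocks larger than $N^{1/500}$ are not covered, and our $N_0$ is very large. We have not optimized the exponent, but this argument does not reach blocks of size comparable to $N$.
\end{remark}

\subsection{Outline for proof}

Normalize $\grw=1$. A comparison with random transpositions disposes of diagrams with many boxes below the first row. What remains is an eigenfunction $f$ of $k$ particles, where $k$ is at most a small power of $N$. The difficulty is that particles which stay close together can be moved by the same blocks, so their energies need not add. The true margin can be as small as $1/(b-1)$, and errors that are merely $o(1)$ are not good enough.

\subsubsection{Particles that are far apart}

Using the resolvent of the RW, we define a set $U$ of ``close'' pairs of vertices, in which each vertex has few partners. We show that if $f$ has very little mass on configurations containing a close pair, then its energy is at least $2-o(1)$. As in \cite{Alon}, we extend $f$ by zero to coinciding positions and use the heat kernel comparison of \cite{AK,HKS}. The additional task is to show that blocks containing two particles may be discarded, even if their rates are huge. For this we smooth $f$ in all variables and use a Caccioppoli-type inequality.

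\subsubsection{Particles that are close together}

Kato's inequality turns $f$ into a nonnegative subsolution for two particles. We show that every such subsolution has polynomially small mass on $U$. The proof uses a Birman--Schwinger operator that is truncated in time, so that its kernel is positive. If its norm were close to $1$ or larger, there would be a nonnegative approximate eigenfunction. We regard that function as a matrix and test it against its positive semidefinite part, which rules it out. The sign that makes this work is the one behind Liggett's comparison inequality \cite[Section VIII.1]{Liggett}. A reduction of spectral gaps to degree two also appears, for continuous exchange models, in the work of Caputo, Quattropani and Sau \cite{CQS}.

\section{Set-up}

Let $X=\{1,\dots,N\}$. For $B\subseteq X$, let $S_B\le S_N$ be the group of permutations supported on $B$. In the group algebra, put
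$$P_B=\frac1{|B|!}\sum_{\sigma\in S_B}\sigma,\qquad Q_B=I-P_B,\qquad D_{xy}=I-(x\,y),\qquad H=\sum_Bc_BQ_B ,$$
with $D_{xx}=0$. In every orthogonal representation, $P_B$ and $Q_B$ are orthogonal projections. The generator of the IP is $-H$ in the regular representation. Throughout, all blocks satisfy $2\le|B|\le b$, and inner products use counting measure.

We write $p_B$, $q_B$ and $L$ for the matrices of $P_B$, $Q_B$ and $H$ on $\R^X$. Thus $-L$ generates the RW, and
$$\langle v,Lv\rangle=\sum_Bc_B\|q_Bv\|^2=\sum_{\{x,y\}}w_{xy}(v_x-v_y)^2,\qquad w_{xy}=\sum_{B\ni x,y}\frac{c_B}{|B|}\quad(x\ne y).$$
We set $w_{xx}=0$.

For a partition $\mu$ of $N$, let $\lambda_\mu$ be the smallest eigenvalue of $H$ in the corresponding irreducible representation. The \emph{level} of $\mu$ is $k=N-\mu_1$. Then $\grw=\lambda_{(N-1,1)}$, and $\gip$ is the minimum of $\lambda_\mu$ over all $\mu$ of positive level.

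\begin{conjecture}[Caputo]
For all $N$ and all rates, $\lambda_\mu\ge\grw$ whenever $\mu$ has level at least $2$.
\end{conjecture}

Let $X^{(k)}$ be the set of $k$-tuples of distinct vertices. Call $f:X^{(k)}\to\R$ \emph{centered} if its sum over each variable vanishes. By Young's rule \cite{Sagan}, a representation of level $k$ occurs in $\R^{X^{(k)}}$ but not in $\R^{X^{(k-1)}}$. Hence it can be realized on centered functions on $X^{(k)}$.

Let $\cS$ be the space of symmetric functions on $X^{(2)}$. We identify it with the symmetric $N\times N$ matrices with zero diagonal. Inner products and norms of such matrices are Hilbert--Schmidt. The centered elements form a subspace $\cS_0$, which is the representation $(N-2,2)$.

Before starting the proof, we check that the constant in Theorem \ref{thm:second} is the right one.

\begin{proposition}\label{prop:sharp}
Let $b<N$ be even numbers. There is a hypergraph with blocks of size $b$ for which $\grw>0$ and
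$$\lambda_{(N-2,2)}\le\frac b{b-1}\cdot\frac{N-1}N\,\grw .$$
\end{proposition}

\begin{proof}
For $b=2$, the complete graph gives equality, by \eqref{eq:content} below. For $b\ge4$, split $X$ into pairs. Give the same rate to every union of $b/2$ pairs, normalized so that each vertex lies in blocks of total rate $1$. On functions that sum to zero on each pair, $L$ is the identity. On functions that are constant on each pair and have total sum zero, $L$ is the scalar
$$1-\frac2b\cdot\frac{N-b}{N-2}=\frac{(b-2)N}{b(N-2)}=\grw .$$
Let $F\in\cS$ be the indicator that $x$ and $y$ form one of the pairs. Then $F-\frac1{N-1}$ belongs to $\cS_0$ and has squared norm $N(N-2)/(N-1)$. Each block has $\|Q_BF\|^2=b(b-2)/(b-1)$, and $\sum_Bbc_B=N$. The Rayleigh quotient gives the claim.
\end{proof}

There is nothing to prove in Theorem \ref{thm:second} if $\grw=0$. From now on we normalize $\grw=1$. In particular, the graph with weights $w$ is connected.

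\section{Comparison with a Graph}

The interchange process on the graph $w$ corresponds to
$$H^w=\sum_{\{x,y\}}w_{xy}D_{xy}=\sum_Bc_BC_B,\qquad C_B=\frac1{|B|}\sum_{\{x,y\}\subseteq B}D_{xy}.$$
Its matrix on $\R^X$ is again $L$. We recall from \cite{DS} that, if $|B|=m$, then $C_B$ acts on the irreducible representation $\nu$ of $S_B$ as the scalar
\begin{equation}\label{eq:content}
\frac1m\Big[\binom m2-\sum_{(i,j)\in\nu}(j-i)\Big].
\end{equation}

\begin{lemma}\label{lem:graph}
In every orthogonal representation, $H^w\le bH$. On $\cS$, we have $H^w\le\frac{2(b-1)}bH$.
\end{lemma}

\begin{proof}
The scalar \eqref{eq:content} vanishes for the trivial representation and is always at most $m-1$. So $C_B\le bQ_B$. The restriction of $\cS$ to $S_B$ contains no diagrams other than $(m)$, $(m-1,1)$ and $(m-2,2)$. Their scalars are $0$, $1$ and $2(m-1)/m$, each at most $2(b-1)/b$.
\end{proof}

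We use the octopus inequality \cite[Theorem 2.3]{CLR}. It says that, for a vertex $x$ and numbers $a_y\ge0$ indexed by $y\ne x$, in every orthogonal representation,
$$\sum_{\{y,z\}\not\ni x}a_ya_zD_{yz}\le\Big(\sum_{y\ne x}a_y\Big)\sum_{y\ne x}a_yD_{xy}.$$
The following consequence is the comparison principle of \cite{AK} and \cite[Proposition 3]{HKS}. We include the short proof.

\begin{lemma}\label{lem:heat}
Let $h_t=e^{-tL}$. For all $t>0$, we have $\sum_{\{x,y\}}h_t(x,y)D_{xy}\le tH^w$.
\end{lemma}

\begin{proof}
For a probability vector $a$ on $X$, the octopus inequality gives
$$\sum_{y,z\in X}a_ya_zD_{yz}\le\big(2a_x+2(1-a_x)\big)\sum_ya_yD_{xy}=2\sum_ya_yD_{xy}.$$
Take $a=h_t(x,\cdot)$ and sum over $x$. Writing $\Phi(t)$ for the left side of the lemma, we get $\Phi(2t)\le2\Phi(t)$. Hence $\Phi(t)\le2^j\Phi(2^{-j}t)$, which tends to $tH^w$ as $j\to\infty$.
\end{proof}

\begin{corollary}\label{cor:high}
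If $\mu$ has level $k$, then $\lambda_\mu\ge k/(4b\log 2N)$.
\end{corollary}

\begin{proof}
At $t=\log2N$ we have $h_t(x,y)\ge N^{-1}-e^{-t}=(2N)^{-1}$. So $bH\ge H^w\ge C_X/(2\log2N)$. The contents of $\mu$ sum to at most $\sum_i\binom{\mu_i}2\le N(\mu_1-1)/2$. By \eqref{eq:content}, $C_X\ge k/2$ in the representation $\mu$.
\end{proof}

If all particles but the first are frozen, a function on $X^{(k)}$ is undefined at $k-1$ vertices. The next lemma fills these holes at a cost polynomial in $k$. Its proof is a path comparison in the style of \cite{DSC}.

\begin{lemma}\label{lem:holes}
Let $k\ge2$ and $f:X^{(k)}\to\R$. For $\omega\in X^{(k-1)}$, let $\tilde f_\omega\in\R^X$ agree with $f(\cdot,\omega)$ off $\omega$ and satisfy $L\tilde f_\omega=0$ on $\omega$. Then
$$\sum_\omega\langle\tilde f_\omega,L\tilde f_\omega\rangle\le8k^3\langle f,H^wf\rangle .$$
\end{lemma}

\begin{proof}
Let $A$ be the set underlying $\omega$, and let $w_x=\sum_yw_{xy}$. An \emph{excursion} is a walk $z_0,z_1,\dots,z_{m+1}$, with $m\ge0$, whose endpoints lie outside $A$ and whose other vertices lie in $A$. Give it the weight
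$$w_{z_0z_1}\prod_{i=1}^m\frac{w_{z_iz_{i+1}}}{w_{z_i}},$$
which is invariant under reversal. Counted with multiplicity, the traversals of a directed edge $(x,y)$ have total weight $w_{xy}$. Indeed, the jump chain of the RW, continued forward from $y$ or backward from $x$, reaches $X\setminus A$ with probability one.

Erase the loops from each excursion with distinct endpoints. This gives weights $\rho_A(\pi)$ on self-avoiding paths $\pi=(a,y_1,\dots,y_l,a')$, where $l\le k-1$, and $\sum_{\pi\ni e}\rho_A(\pi)\le2w_e$ for each undirected edge $e$. On $A$, the value of $\tilde f_\omega$ is the expected value at the exit point. Together with reversal invariance, this gives
$$\langle\tilde f_\omega,L\tilde f_\omega\rangle=\sum_{a\notin A}f(a,\omega)\,(L\tilde f_\omega)(a)=\frac12\sum_\pi\rho_A(\pi)\big(f(a,\omega)-f(a',\omega)\big)^2 .$$

Let $e_0,\dots,e_l$ be the edges of $\pi$. Applying the transpositions along $e_0,\dots,e_l,e_{l-1},\dots,e_0$ takes $(a,\omega)$ to $(a',\omega)$. By Cauchy--Schwarz, the square above is at most $2k$ times the sum of the squared increments $(f(\bz)-f(\tau_e\bz))^2$ along this sequence. Here $\bz$ is the current tuple and $\tau_e$ is the next transposition.

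Fix $\bz$ and $e$. Up to the middle step, $\bz$ occupies $A\cup\{a\}$. After that, it occupies all of $A\cup\{a,a'\}$ except one endpoint of $e$. In both cases $A$ is contained in $\bz\cup e$, a set of at most $k+1$ points. So there are at most $\binom{k+1}2\le k^2$ possibilities for $A$. Given $A$ and $\pi$, the edge $e$ occurs at most twice in the sequence, and each occurrence determines the initial tuple. The total coefficient of $(f(\bz)-f(\tau_e\bz))^2$ is therefore at most $\frac12\cdot2k\cdot k^2\cdot2\cdot2w_e=4k^3w_e$. Since $\langle f,H^wf\rangle=\frac12\sum_{\bz,e}w_e(f(\bz)-f(\tau_e\bz))^2$, the lemma follows.
\end{proof}

\section{Particles That Are Far Apart}

For the rest of the paper, fix $\epsilon\in(0,1]$, assume $b\le N^{\epsilon/500}$, and put
$$M=N^{\epsilon/480}.$$
We take $N$ large in terms of $\epsilon$. All terms $o(1)$ refer to $N\to\infty$ and are uniform in the hypergraph. Define
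$$\kappa=M^2,\qquad R=\kappa(\kappa+L)^{-1}=\int_0^\infty\kappa e^{-\kappa t}h_t\,dt,\qquad S=R+R^2 .$$
The matrix $R$ is symmetric and stochastic, $0\le R\le I$ as an operator, and $LR=\kappa(I-R)$. The set of \emph{close pairs} is
$$U=\{(x,y)\in X^{(2)}:S(x,y)\ge M^{-11}\}.$$
It is symmetric, and each vertex has at most $\Delta=2M^{11}$ partners in it. For $f:X^{(k)}\to\R$, put
$$\cN(f)=\sum_\bx f(\bx)^2\,\#\{(i,j):(x_i,x_j)\in U\}.$$

We first bound the energy of a smoothed function near a given vertex.

\begin{lemma}\label{lem:cacc}
For $v\in\R^X$ and $y\in X$, and with $R(y,B)=\sum_{z\in B}R(y,z)$,
$$\sum_Bc_BR(y,B)\|q_BRv\|^2\le b\kappa\sum_xR(y,x)v_x^2 .$$
\end{lemma}

\begin{proof}
Let $u=Rv$ and $\Gamma_z=\sum_{z'}w_{zz'}(u_z-u_{z'})^2$. For $z\in B$ we have $\|q_Bu\|^2\le\sum_{z'\in B}(u_z-u_{z'})^2$. So the left side is at most $b\,(R\Gamma)_y$. Now $\Gamma=2u\,Lu-L(u^2)$ and $Lu=\kappa(v-u)$, where products are pointwise. Therefore
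$$R\Gamma=\kappa\big[R(2uv-u^2)-u^2\big]\le\kappa R(v^2).\qedhere$$
\end{proof}

\begin{proposition}\label{prop:far}
Let $2\le k\le M$, and let $f:X^{(k)}\to\R$ be centered, with
$$\|f\|=1,\qquad\langle f,H^wf\rangle\le2M,\qquad\cN(f)\le M^{-9}.$$
Then both $\langle f,Hf\rangle$ and $\langle f,H^wf\rangle$ are at least $2-o(1)$.
\end{proposition}

\begin{proof}
Extend $f$ by zero to $X^k$. For a function $g$ on $X^k$ and $\omega\in X^{k-1}$, write $g_\omega=g(\cdot,\omega)$. The energy from blocks that contain only the first particle is
$$\cE_1=\sum_Bc_B\sum_{\omega:\ \omega\cap B=\emptyset}\|q_Bf_\omega\|^2 .$$
Define $\cE_2$ in the same way for the second particle. For each $B$, these two sums involve disjoint $S_B$-invariant sets of tuples, and on those sets $C_B$ acts as $Q_B$. Hence $\langle f,Hf\rangle$ and $\langle f,H^wf\rangle$ are both at least $\cE_1+\cE_2$. By symmetry it suffices to prove $\cE_1\ge1-o(1)$. All errors will be controlled by
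$$\Xi=\sum_\bx f(\bx)^2\sum_{i\ne j}S(x_i,x_j)\le k^2M^{-11}+2\cN(f)\le3M^{-9}.$$

\emph{Step 1: smoothing.} Let $R_i$ and $L_i$ act on the $i$th variable. We have
$$\langle f,(I-R_i)f\rangle=\frac12\sum_{\bx\in X^k}\sum_yR(x_i,y)\big(f(\bx)-f(\bx^{i\to y})\big)^2,$$
where $\bx^{i\to y}$ has $x_i$ replaced by $y$. Sum over $i$. Moves within $X^{(k)}$ are transpositions, and moves between $X^{(k)}$ and its complement contribute at most $\Xi$. Integrating Lemma \ref{lem:heat} against $\kappa e^{-\kappa t}dt$, we obtain
$$\sum_i\langle f,(I-R_i)f\rangle\le\kappa^{-1}\langle f,H^wf\rangle+\Xi=o(1).$$
Put $g=R_1\cdots R_kf$ and $a=\langle g,L_1g\rangle$. The operators $R_i$ commute with each other and with $L_1$, and they lie between $0$ and $I$. Consequently $\|g\|\ge\langle f,g\rangle\ge1-o(1)$, and $a\le\langle f,L_1g\rangle$. Each $g_\omega$ has sum zero, so $a\ge\|g\|^2$. Thus
\begin{equation}\label{eq:a}
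1-o(1)\le a\le\langle f,L_1g\rangle .
\end{equation}

\emph{Step 2: filling the holes.} Let $\tilde f_\omega$ be given by Lemma \ref{lem:holes} for $\omega\in X^{(k-1)}$, and let it be zero for other $\omega$. Then
$$\tilde\cE:=\langle\tilde f,L_1\tilde f\rangle\le16M^4 .$$
Since $f_\omega$ has sum zero and $\tilde f_\omega-f_\omega$ is supported on fewer than $k$ points, the Poincar\'e inequality gives
$$\|\tilde f_\omega-f_\omega\|^2\le\|\tilde f_\omega\|^2\le\langle\tilde f_\omega,L\tilde f_\omega\rangle+\frac kN\|\tilde f_\omega-f_\omega\|^2 .$$
So $\|\tilde f-f\|^2\le2\tilde\cE$.

Next, $L_1g=\kappa(g'-g)$ with $g'=R_2\cdots R_kf$. By Jensen's inequality, for $j\ge2$,
$$\sum_{\bx:\,x_1=x_j}\big(g'(\bx)^2+g(\bx)^2\big)\le\sum_\bx f(\bx)^2\,(R+R^2)(x_1,x_j).$$
The function $\tilde f-f$ is supported on the union of the sets $\{x_1=x_j\}$. On that union, $L_1g$ has squared norm at most $2\kappa^2\Xi$. Therefore
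\begin{equation}\label{eq:holeterm}
|\langle\tilde f-f,L_1g\rangle|\le2\kappa(\tilde\cE\,\Xi)^{1/2}.
\end{equation}

\emph{Step 3: discarding blocks that meet other particles.} Write
$$\langle\tilde f,L_1g\rangle=\sum_\omega\sum_Bc_B\langle q_B\tilde f_\omega,q_Bg_\omega\rangle .$$
If $B$ misses $\omega$, then $\tilde f_\omega=f_\omega$ on $B$. These terms contribute at most $(\cE_1a)^{1/2}$. The others contribute at most $(\tilde\cE a')^{1/2}$, where, writing $\omega=(x_2,\dots,x_k)$,
$$a'=\sum_{j\ge2}\sum_\omega\sum_{B\ni x_j}c_B\|q_Bg_\omega\|^2 .$$
Each $g_\omega$ is an average of the vectors $Rf_{\omega'}$ with respect to the kernel $R^{\otimes(k-1)}(\omega,\omega')$. Jensen's inequality and Lemma \ref{lem:cacc} give
$$a'\le\sum_{j\ge2}\sum_\omega\sum_Bc_BR(x_j,B)\|q_BRf_\omega\|^2\le b\kappa\,\Xi\le\kappa^2\Xi .$$
Combining this with \eqref{eq:a} and \eqref{eq:holeterm},
$$a\le(\cE_1a)^{1/2}+3\kappa(\tilde\cE\,\Xi)^{1/2}=(\cE_1a)^{1/2}+O(M^{-1/2}).$$
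Since $a\ge1-o(1)$, it follows that $\cE_1\ge1-o(1)$.
\end{proof}

\section{Particles That Are Close Together}

In this section all operators act on $\cS$. Put
$$\eta=\frac\epsilon2,\qquad\Lambda=1+\frac{1-\eta}{b-1},\qquad H'=\eta H+(1-\eta)\frac b{2(b-1)}H^w,\qquad K=4M^9 .$$
Note that $\Lambda\le2-\eta$. Both $-H$ and $-H'$ are Markov generators, and $H\ge H'$ by Lemma \ref{lem:graph}. We write $1_U$ for multiplication by the indicator of $U$.

\begin{corollary}\label{cor:far}
For $\psi\in\cS_0$, we have $\langle\psi,(H'+K1_U)\psi\rangle\ge(\Lambda+\eta/2)\|\psi\|^2$.
\end{corollary}

\begin{proof}
Let $\|\psi\|=1$. We may assume that the left side is at most $2$. Then $\langle\psi,H^w\psi\rangle\le8$ and $\cN(\psi)=2\|1_U\psi\|^2\le M^{-9}$. Proposition \ref{prop:far} gives
$$\langle\psi,H'\psi\rangle\ge\Big(\eta+(1-\eta)\frac b{2(b-1)}\Big)(2-o(1))=\Lambda+\eta-o(1).\qedhere$$
\end{proof}

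The next lemma is exact, and it is the source of the constant $\Lambda$. Let $J$ be the orthogonal projection of $\R^X$ onto the constants.

\begin{lemma}\label{lem:positive}
Suppose that $F\in\cS$ has nonnegative entries. Write
$$(I-J)F(I-J)=Z-Z',$$
where $Z$ and $Z'$ are positive semidefinite and $ZZ'=0$. Then $\langle Z,F\rangle=\|Z\|^2$ and $\langle Z,H'F\rangle\ge\Lambda\|Z\|^2$.
\end{lemma}

\begin{proof}
We have $ZJ=0$, which gives the first claim. It also gives
$$\sum_Bc_B\|q_BZ\|^2=\tr(ZLZ)\ge\|Z\|^2 .$$
For any set $B$ with $|B|\ge2$, let $m_B\ge0$ be the mean of the off-diagonal entries of $F$ on $B\times B$. Comparing entries shows that $P_BF=p_BFp_B-m_Bq_B$. Since $p_B$ commutes with $J$,
\begin{align}
\langle Z,Q_BF\rangle&=\|Z\|^2-\|p_BZp_B\|^2+\tr(Zp_BZ'p_B)+m_B\tr(q_BZ)\notag\\
&=\|q_BZ\|^2+\|p_BZq_B\|^2+\tr(Zp_BZ'p_B)+m_B\tr(q_BZ).\label{eq:four}
\end{align}
All four terms are nonnegative. Hence $\langle Z,HF\rangle\ge\|Z\|^2$.

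For $B=\{x,y\}$ we can do better. Here $q_B=ee^T$ for a unit vector $e$ orthogonal to the constants. Put $z=\langle e,Ze\rangle$ and $z'=\langle e,Z'e\rangle$. Then $z-z'=\langle e,Fe\rangle=-m_B\le0$. Because $ZZ'=0$, the third term in \eqref{eq:four} equals $zz'$, which is at least $z^2$. Also $\|p_BZq_B\|^2+z^2=\|q_BZ\|^2$. So $\langle Z,Q_BF\rangle\ge2\|q_BZ\|^2$. Since $H^w=\sum_{\{x,y\}}2w_{xy}Q_{\{x,y\}}$, we get $\langle Z,H^wF\rangle\ge2\tr(ZLZ)\ge2\|Z\|^2$. Finally, $\eta+(1-\eta)b/(b-1)=\Lambda$.
\end{proof}

Let $\Pi$ be the orthogonal projection of $\cS$ onto the complement of $\cS_0$. It commutes with $H$ and $H'$. Its range consists of the functions $F(x,y)=u_x+u_y$. For these, $\|F\|^2\ge2(N-2)\|u\|^2$ and $\|1_UF\|^2\le4\Delta\|u\|^2$. So, in operator norm,
\begin{equation}\label{eq:delta}
\|1_U\Pi\|\le\delta:=2\sqrt{\Delta/N}.
\end{equation}
In what follows, inequalities between elements of $\cS$ are entrywise.

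\begin{lemma}\label{lem:dichotomy}
Let $\cH$ be $H$ or $H'$, and let $\lambda_*\le\Lambda$. At least one of the following holds.
\begin{enumerate}
\item[(a)] Every $G\in\cS$ with $G\ge0$ and $\cH G\le\lambda_*G$ satisfies $\|1_UG\|\le M^{-6}\|G\|$.
\item[(b)] There are $\lambda\le\lambda_*$ and $F\in\cS$ with $F\ge0$ such that
$$\tfrac12\le\|1_UF\|\le1,\qquad\delta\|F\|\le M^{-1},\qquad\|(\cH-\lambda)F\|\le8M^{-8}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Put $T=96\epsilon^{-1}\log M$. Since $N=M^{480/\epsilon}$,
\begin{equation}\label{eq:T}
e^{-\eta T/2}=M^{-24},\qquad\delta e^{2T}=2\sqrt2\,M^{11/2-48/\epsilon}\le M^{-42}.
\end{equation}
For $\lambda\le\lambda_*$, define
$$A_\lambda=\cH+K1_U-\lambda,\qquad\tilde A_\lambda=\cH+K(I-\Pi)1_U(I-\Pi)-\lambda .$$
Both operators are at least $-2$, and $\|A_\lambda-\tilde A_\lambda\|\le2K\delta$ by \eqref{eq:delta}. The operator $\tilde A_\lambda$ commutes with $\Pi$, and it is at least $\eta/2$ on $\cS_0$ by Corollary \ref{cor:far}. Duhamel's formula and \eqref{eq:T} therefore give
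\begin{equation}\label{eq:tail}
\|e^{-TA_\lambda}1_U\|\le e^{-\eta T/2}+\delta e^{2T}+2K\delta Te^{2T}\le M^{-23}.
\end{equation}

The semigroup $e^{-tA_\lambda}$ preserves nonnegative functions. So the symmetric operator
$$\mathcal B_\lambda=K\,1_U\int_0^Te^{-tA_\lambda}\,dt\ 1_U$$
has a nonnegative kernel. Its norm is continuous in $\lambda$ and tends to zero as $\lambda\to-\infty$. Put $\theta=1-M^{-17}$.

Suppose first that $\|\mathcal B_{\lambda_*}\|\le\theta$. Let $G$ be as in (a), and write $A=A_{\lambda_*}$. Then $AG\le K1_UG$, so
$$0\le G=\int_0^Te^{-tA}AG\,dt+e^{-TA}G\le K\int_0^Te^{-tA}1_UG\,dt+e^{-TA}G .$$
Multiply by $1_U$, take norms, and use the adjoint of \eqref{eq:tail}. This gives $\|1_UG\|\le\theta\|1_UG\|+M^{-23}\|G\|$, which is (a).

Otherwise there is a $\lambda\le\lambda_*$ with $\|\mathcal B_\lambda\|=\theta$. By the Perron--Frobenius theorem, $\mathcal B_\lambda\phi=\theta\phi$ for a unit vector $\phi\ge0$ supported on $U$. Let
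$$F=K\int_0^Te^{-tA_\lambda}\phi\,dt .$$
Then $F\ge0$, $1_UF=\theta\phi$ and $\|F\|\le Ke^{2T}$. Moreover $A_\lambda F=K\phi-Ke^{-TA_\lambda}\phi$, so
$$(\cH-\lambda)F=K(1-\theta)\phi-Ke^{-TA_\lambda}\phi .$$
Now (b) follows from \eqref{eq:T} and \eqref{eq:tail}.
\end{proof}

We apply this lemma twice: first to $H'$, to bound the two-particle spectrum, and then to $H$.

\begin{proposition}\label{prop:two}
On $\cS_0$, we have $H\ge\Lambda-M^{-2}$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:dichotomy} with $\cH=H'$ and $\lambda_*=\Lambda-M^{-2}$. Suppose that (b) holds, and let $Z$ be as in Lemma \ref{lem:positive}. Then
$$M^{-2}\|Z\|^2\le\langle Z,(H'-\lambda)F\rangle\le8M^{-8}\|Z\|,$$
so $\|Z\|\le8M^{-6}$.

For a lower bound on $\|Z\|$, let $\phi=1_UF$ and $Y=\phi+\operatorname{diag}(\phi\one)$, where $\phi\one$ is the vector of row sums. The matrix $Y$ is positive semidefinite, since $\langle v,Yv\rangle=\frac12\sum_{x,y}\phi(x,y)(v_x+v_y)^2$. Each row of $\phi$ has at most $\Delta$ nonzero entries. Hence $\|Y\|^2\le1+\Delta$ and $\|YJ\|=2\|\phi\one\|/\sqrt N\le\delta$. It follows that
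$$\tfrac14\le\langle Y,F\rangle\le\langle Y,Z-Z'\rangle+2\delta\|F\|\le\sqrt{1+\Delta}\,\|Z\|+2M^{-1}=O(M^{-1/2}).$$
This is impossible for large $N$. So (a) holds.

Now suppose that $\psi\in\cS_0$ is a unit eigenvector of $H'$ with eigenvalue at most $\lambda_*$. Since $-H'$ is a Markov generator, $H'|\psi|\le\lambda_*|\psi|$. By (a), $K\|1_U\psi\|^2\le4M^{-3}$, which contradicts Corollary \ref{cor:far}. Thus $H\ge H'\ge\lambda_*$ on $\cS_0$.
\end{proof}

\begin{corollary}\label{cor:deloc}
If $G\in\cS$ satisfies $G\ge0$ and $HG\le(\Lambda-2M^{-2})G$, then $\|1_UG\|\le M^{-6}\|G\|$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:dichotomy} with $\cH=H$ and $\lambda_*=\Lambda-2M^{-2}$. Suppose that (b) holds, and let $F_0=(I-\Pi)F$. By \eqref{eq:delta}, $\|F_0\|\ge\|1_UF\|-\delta\|F\|\ge1/3$. Proposition \ref{prop:two} then gives
$$\|(H-\lambda)F\|\ge\|(H-\lambda)F_0\|\ge M^{-2}/3,$$
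contrary to (b). So (a) holds.
\end{proof}

\section{Completion of the Proof of the Main Theorem}

It remains to pass from $k$ particles to two. We use the following form of Kato's inequality.

\begin{lemma}\label{lem:kato}
Let $k\ge2$, and suppose that $f:X^{(k)}\to\R$ satisfies $Hf=\lambda f$. For $x\ne y$, let $1_{xy}$ be the indicator of the tuples that contain both $x$ and $y$, and put $G(x,y)=\|1_{xy}f\|$. Then $G\in\cS$, and
$$HG\le\lambda G,\qquad\|G\|^2=k(k-1)\|f\|^2,\qquad\|1_UG\|^2=\cN(f).$$
\end{lemma}

\begin{proof}
The two identities follow by counting ordered pairs of particles. For $\sigma\in S_N$, Cauchy--Schwarz gives
$$\langle1_{xy}f,\sigma f\rangle\le G(x,y)\,G(\sigma^{-1}x,\sigma^{-1}y).$$
Average over $S_B$ and sum with the rates $c_B$. This yields
$$\lambda G(x,y)^2=\langle1_{xy}f,Hf\rangle\ge G(x,y)\,(HG)(x,y).$$
Where $G(x,y)>0$, divide by it. Where $G(x,y)=0$, we have $(HG)(x,y)\le0$ because $G\ge0$.
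\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:second} and \ref{thm:main}]
Let $\mu$ have level $k\ge2$. For large $N$ we have $8b\log2N\le M$. So if $k>M$, Corollary \ref{cor:high} gives $\lambda_\mu\ge2$, which is enough.

Now let $k\le M$, and suppose that $\lambda_\mu\le\Lambda-2M^{-2}$. Choose a centered unit vector $f$ on $X^{(k)}$ with $Hf=\lambda_\mu f$. By Lemma \ref{lem:kato} and Corollary \ref{cor:deloc},
$$\cN(f)\le M^{-12}k^2\le M^{-10}.$$
By Lemma \ref{lem:graph}, $\langle f,H^wf\rangle\le2b\le2M$. Proposition \ref{prop:far} therefore gives $\lambda_\mu\ge2-o(1)$. For large $N$, this contradicts $\Lambda\le2-\eta$. Hence
$$\lambda_\mu>\Lambda-2M^{-2}=1+\frac{1-\epsilon/2}{b-1}-2M^{-2}\ge1+\frac{1-\epsilon}{b-1},$$
where the last step uses $b\le M$ and $M\ge4/\epsilon$. This proves Theorem \ref{thm:second}. Taking $\epsilon=1$ and $b=\lfloor N^{1/500}\rfloor$ shows that no representation of level at least $2$ has an eigenvalue below $\grw$, which is Theorem \ref{thm:main}.
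\end{proof}

\begin{thebibliography}{99}

\bibitem{Alon} G. Alon, Spectral comparison on Specht modules and mixing of the interchange process, arXiv:2610.22151.

\bibitem{AK} G. Alon and G. Kozma, Comparing with octopi, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56 (2020); arXiv:1811.10537.

\bibitem{AKP} G. Alon, G. Kozma and D. Puder, On the Aldous--Caputo spectral gap conjecture for hypergraphs, \emph{Math. Proc. Cambridge Philos. Soc.} (2025); arXiv:2311.02505.

\bibitem{BC} A. Bristiel and P. Caputo, Entropy inequalities for random walks and permutations, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 60 (2024).

\bibitem{CLR} P. Caputo, T. M. Liggett and T. Richthammer, Proof of Aldous' spectral gap conjecture, \emph{J. Amer. Math. Soc.} 23 (2010), 831--851.

\bibitem{CQS} P. Caputo, M. Quattropani and F. Sau, Aldous' spectral gap phenomena in stochastic exchange models, arXiv:2609.10450.

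\bibitem{Cesi} F. Cesi, A few remarks on the octopus inequality and Aldous' spectral gap conjecture, \emph{Comm. Algebra} 44 (2016).

\bibitem{DSC} P. Diaconis and L. Saloff-Coste, Comparison techniques for random walk on finite groups, \emph{Ann. Probab.} 21 (1993).

\bibitem{DS} P. Diaconis and M. Shahshahani, Generating a random permutation with random transpositions, \emph{Z. Wahrsch. Verw. Gebiete} 57 (1981).

\bibitem{HJ} S. Handjani and D. Jungreis, Rate of convergence for shuffling cards by transpositions, \emph{J. Theoret. Probab.} 9 (1996).

\bibitem{HKS} J. Hermon, G. Kozma and J. Salez, Universality of cutoff for the exclusion process, arXiv:2609.31187.

\bibitem{LP} N. Levhari and D. Puder, Aldous-type spectral gaps in generalized symmetric groups, arXiv:2605.22101.

\bibitem{Liggett} T. M. Liggett, \emph{Interacting Particle Systems}, Springer, 1985.

\bibitem{Morris} B. Morris, Spectral gap for the interchange process in a box, \emph{Electron. Commun. Probab.} 13 (2008); arXiv:0805.0480.

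\bibitem{NSS} B. Nachtergaele, W. Spitzer and S. Starr, Asymptotic ferromagnetic ordering of energy levels for the Heisenberg model on large boxes, arXiv:1509.00907.

\bibitem{Piras} D. Piras, \emph{Generalizations of Aldous' spectral gap conjecture}, thesis, Universit\`a Roma Tre, 2010.

\bibitem{Sagan} B. E. Sagan, \emph{The Symmetric Group}, second edition, Springer, 2001.

\bibitem{SC} S. Starr and M. Conomos, Asymptotics of the spectral gap for the interchange process on large hypercubes, arXiv:0802.1368.

\end{thebibliography}

\end{document}
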